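\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\baselineskip=15.5pt

\title[Fundamental group of a Hilbert scheme]{Fundamental group of the
Hilbert scheme of a flag variety}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be either a product of $n$ projective lines or the variety of complete
flags in $k^n$, where $k$ is an algebraically closed field. Let $\Hilb^P(X)$
parametrize the subschemes of $X$ on which every line bundle of $X$ has a
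prescribed Euler characteristic. We prove that, in contrast with the case of a
projective space, $\Hilb^P(X)$ can have any number of connected components,
and that its algebraic fundamental group can be the profinite completion of
any finitely presented group.

For $k={\mathbb C}$, we show that every finite simplicial complex is a
homotopy retract of such a Hilbert scheme, with the same connected components
and the same fundamental groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a flag variety over an algebraically closed field $k$ of any
characteristic. By the Hilbert polynomial of a closed subscheme $Y\subset X$
we mean the function
$$
{\rm Pic}(X)\,\longrightarrow\,{\mathbb Z}\, ,\qquad
L\,\longmapsto\,\chi(Y,\,L|_Y)\, .
$$
The subschemes with a given Hilbert polynomial $P$ form a projective scheme
$\Hilb^P(X)$. For any polarization of $X$, it is open and closed in the usual
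Hilbert scheme. Only its topology will concern us, so we give it the reduced
structure.

When $X$ is a projective space, $\Hilb^P(X)$ is connected by a theorem of
Hartshorne \cite{Ha}. Horrocks showed that the fundamental group of such a
parameter space is governed by the fixed points of a unipotent group
\cite{Ho}. The group-theoretic tools behind these results are available on
every flag variety. This leads to the problem of deciding whether $\Hilb^P(X)$
is always connected and simply connected, already for a product of projective
spaces, and if it is not, of finding which fundamental groups occur.

The answer is the following (see Theorems \ref{thm1}, \ref{thm2} and
\ref{thm3}):

\begin{theorem}\label{thm0}
Let $\Delta$ be a nonempty finite simplicial complex. Let $X$ be either
$(\PP^1)^n$ or the variety of complete flags in $k^n$, with $n$ sufficiently
large. Then there is a polynomial $P$ such that $H=\Hilb^P(X)$ has the
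following properties.
\begin{enumerate}
\item The connected components of $H$ are in bijection with those of
$|\Delta|$. The algebraic fundamental group of each one is the profinite
completion of the fundamental group of the corresponding component of
$|\Delta|$.

\item If $k={\mathbb C}$, there is a continuous map
$H({\mathbb C})\longrightarrow|\Delta|$ which has a right homotopy inverse, is
bijective on connected components, and induces isomorphisms of topological
fundamental groups.
\end{enumerate}
\end{theorem}

Thus the topological fundamental groups of these Hilbert schemes are exactly
the finitely presented groups. The polynomial $P$ is explicit, and it does not
depend on $k$; see \eqref{P}. The dimension of the subschemes and the Picard
number of $X$ grow with $\Delta$, and nothing is claimed about Grassmannians or
products of two projective spaces.

Several earlier results point in the opposite direction. Spaces of stable maps
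to a flag variety are connected \cite{KP}. Multiplicity-free subvarieties
degenerate to reduced unions of Schubert varieties \cite{Br}, and the
multigraded Hilbert scheme of the diagonal in a product of projective spaces
is connected \cite{CS}. Among negative results, the Hilbert scheme of a
Grassmannian can be disconnected, because the Hilbert polynomial does not
determine the homology class \cite{Se}; on the varieties in Theorem \ref{thm0}
it does. Santos \cite{Sa} found disconnected examples among the multigraded
Hilbert schemes of Haiman and Sturmfels \cite{HS}, where one fixes a Hilbert
function and is free to choose the grading. Vakil \cite{Va} and Jelisiejew
\cite{Je} proved that the singularities of Hilbert schemes are arbitrarily
bad. Theorem \ref{thm0} is a global counterpart of these local statements.

The proof has two parts. Coverings of $H$ are trivial along orbit closures of
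the additive group, and so they are determined by their restriction to the
fixed locus of a maximal unipotent group. We then choose $P$ so that this
locus is a union of products of projective spaces arranged according to
$\Delta$, and so that all its coverings extend to $H$.

\section{Coverings and fixed points}

A \emph{covering} of a projective $k$--scheme $M$ will mean one of two things:
a finite \'etale morphism to $M$, or, when $k={\mathbb C}$, a topological
covering of $M({\mathbb C})$ of possibly infinite degree. Topological terms
refer to the Zariski topology in the first case and to the classical topology
in the second. Points are closed points, and fixed loci are reduced.

The next proposition is due to Horrocks \cite{Ho}; for topological coverings
see Carrell and Sommese \cite{CaS}. We give a proof that treats both cases.

\begin{proposition}\label{prop1}
Let a smooth connected unipotent group $U$ act on a reduced projective scheme
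$M$, and let $\varphi:\widetilde M\longrightarrow M$ be a covering. Then
$$
\pi_0(\varphi^{-1}(M^U))\,\longrightarrow\,\pi_0(\widetilde M)
$$
is a bijection.
\end{proposition}

\begin{proof}
If $U$ is nontrivial, it has a normal subgroup $U_1\cong{\mathbb G}_a$, and
$M^U=(M^{U_1})^{U/U_1}$. By induction we may assume that $U={\mathbb G}_a$.
Put $\Phi=\varphi^{-1}(M^U)$.

The orbit map of $x\in M$ extends to a morphism $\PP^1\longrightarrow M$
sending $0$ to $x$ and $\infty$ to a fixed point. Given $\widetilde x$ over
$x$, this morphism has a unique lift sending $0$ to $\widetilde x$. Let
$\lambda(\widetilde x)\in\Phi$ be the value of the lift at $\infty$. The map
$\lambda$ preserves each connected component of $\widetilde M$, and it is the
identity on $\Phi$. So it is enough to show that the induced map
$\overline\lambda:\widetilde M\longrightarrow\pi_0(\Phi)$ is constant on
connected components.

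Let $f:C\longrightarrow M$ be a morphism from a smooth connected projective
curve, and let $\widetilde C$ be a connected component of $f^*\widetilde M$.
We claim that $\overline\lambda$ is constant on the image of $\widetilde C$.
The rational map
$$
\PP^1\times C\,\dashrightarrow\,M\, ,\qquad (u,c)\,\longmapsto\,u\cdot f(c)\, ,
$$
is $U$--equivariant, so its finitely many points of indeterminacy are fixed.
Blowing up such points repeatedly, we get a smooth surface $S$ with an action
of $U$ and an equivariant morphism $g:S\longrightarrow M$.

Each fiber of $S\longrightarrow C$ is a tree of smooth rational curves. Its
nodes are fixed, and each of its components either is fixed pointwise or has
exactly one fixed point. Hence the fibers of $S^U\longrightarrow C$ are
connected. Moreover, $S^U$ contains a section, namely the strict transform of
$\{\infty\}\times C$. Therefore $S^U\times_C\widetilde C$ is connected. Since
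$\pi_1(S)=\pi_1(C)$, the covering $g^*\widetilde M$ is the pullback of its
restriction $f^*\widetilde M$ to $\{0\}\times C$. We obtain a map
$S^U\times_C\widetilde C\longrightarrow\Phi$, whose image contains
$\lambda(\widetilde x)$ for every $\widetilde x$ in the image of
$\widetilde C$. This proves the claim.

If $\varphi$ is finite \'etale, then $\widetilde M$ is projective, and any two
points of a connected component are joined by a chain of curves. So the claim
finishes the proof in this case.

In the topological case, let $M'$ be the disjoint union of projective
resolutions of the irreducible components of $M$, and let $\widetilde M'$ be
the induced covering. Take two points in one connected component of
$\widetilde M'$ of positive dimension. By the theorems of Bertini and
Lefschetz, their images lie on a smooth curve whose fundamental group surjects
onto that of the relevant component of $M'$. The two points then lie on one
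connected component of the inverse image of this curve. Hence
$\overline\lambda$ is locally constant on $\widetilde M'$. The map
$\widetilde M'\longrightarrow\widetilde M$ is proper and surjective, hence a
quotient map, so $\overline\lambda$ is locally constant on $\widetilde M$.
\end{proof}

\begin{corollary}\label{cor1}
Restriction from coverings of $M$ to coverings of $M^U$ is fully faithful.
\end{corollary}

\begin{proof}
A morphism $\widetilde M_1\longrightarrow\widetilde M_2$ is the same as a union
of connected components of $\widetilde M_1\times_M\widetilde M_2$ having degree
one over $\widetilde M_1$. Apply Proposition \ref{prop1} to this fiber product
and to $\widetilde M_1$.
\end{proof}

\section{Splitting a subscheme}

For a finite set $N$, put $X_N=(\PP^1)^N$. For $F\subset N$, write
$F^c=N\setminus F$ and $t^F=\prod_{c\in F}t_c$, where the $t_c$ are variables.
Let $\cO(t-1)$ be the line bundle of degree $t_c-1$ on the factor indexed by
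$c$. We normalize the Hilbert polynomial of a coherent sheaf $\mathcal F$ on
$X_N$ as
$$
P_{\mathcal F}\,=\,\chi(X_N,\,{\mathcal F}\otimes\cO(t-1))\, ,
$$
and we write $P_Y$ for $P_{\cO_Y}$. If $Z\subset X_{F^c}$ is finite of length
$\ell$, then $P_{Z\times X_F}=\ell\,t^F$. In general, $P_{\mathcal F}$ is a
linear combination of the monomials $t^F$, and its degree is the dimension of
the support of $\mathcal F$. The usual formula for its leading term gives the
following:
\begin{itemize}
\item[$(*)$] If $\dim\supp{\mathcal F}\leq|F|$, then the coefficient of $t^F$
in $P_{\mathcal F}$ is the dimension, over $k(X_F)$, of the space of sections
of $\mathcal F$ on the generic fiber of $X_N\longrightarrow X_F$. In
particular, it is nonnegative.
\end{itemize}

Fix $d\geq2$ and a finite family $\{F_i\}_{i\in I}$ of subsets of $N$ such that
$$
|F_i|\,=\,d\, ,\qquad |F_i\cap F_j|\,\leq\,d-2\quad\text{for }i\neq j\, .
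$$
Also fix positive integers $\ell_i$.

\begin{lemma}\label{lem1}
Let $Y\subset X_N$ be a closed subscheme such that $P_Y-\sum_i\ell_it^{F_i}$
has degree at most $d-2$. Then for each $i$ there is a unique finite subscheme
$Z_i\subset X_{F_i^c}$ of length $\ell_i$ such that
$Y_i:=Z_i\times X_{F_i}$ is contained in $Y$. Moreover, $Y_i$ is the schematic
closure of the generic fiber of $Y\longrightarrow X_{F_i}$.
\end{lemma}

\begin{proof}
We have $\dim Y=d$. Let $V$ be an irreducible component of dimension $d$. Its
function field is generated by affine coordinates $x_c$, $c\in N$, on the
factors. If $\{x_c\}_{c\in F}$ is a transcendence basis, then $t^F$ occurs in
$P_Y$ by $(*)$, so $F=F_i$ for some $i$. If some $x_c$ with $c\notin F_i$ were
nonconstant on $V$, we could exchange it for one element of this basis. This
would give an $F_j$ with $|F_i\cap F_j|=d-1$, which is excluded. Hence
$V=\{{\rm point}\}\times X_{F_i}$.

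Define $Y_i$ to be the schematic closure of the generic fiber of
$Y\longrightarrow X_{F_i}$. By the above, $Y_i\subset R_i\times X_{F_i}$ for a
finite subscheme $R_i\subset X_{F_i^c}$. The direct image ${\mathcal E}_i$ of
$\cO_{Y_i}$ on $X_{F_i}$ is torsionfree, has rank $\ell_i$ by $(*)$, and is a
quotient of $\cO(R_i)\otimes_k\cO_{X_{F_i}}$. Choose $\ell_i$ elements of
$\cO(R_i)$ which give a basis at the generic point. They define an exact
sequence
$$
0\longrightarrow\cO_{X_{F_i}}^{\oplus\ell_i}\longrightarrow{\mathcal E}_i
\longrightarrow{\mathcal T}_i\longrightarrow0
$$
with $\dim\supp{\mathcal T}_i\leq d-1$. As line bundles on $R_i$ are trivial,
$P_{Y_i}=\ell_it^{F_i}+P_{{\mathcal T}_i}$.

Now consider the exact sequence
\begin{equation}\label{seq}
0\longrightarrow{\mathcal K}\longrightarrow\cO_Y\longrightarrow
\bigoplus_i\cO_{Y_i}\longrightarrow{\mathcal G}\longrightarrow0\, .
\end{equation}
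The support of $\mathcal K$ has dimension at most $d-1$. That of $\mathcal G$
lies in the union of the $Y_i\cap Y_j$, so it has dimension at most $d-2$. By
the hypothesis on $P_Y$, the polynomial
$P_{\mathcal K}+\sum_iP_{{\mathcal T}_i}$ therefore has degree at most $d-2$.
By $(*)$, terms of degree $d-1$ cannot cancel in this sum. So each
${\mathcal T}_i$ is supported in codimension at least two. Since $X_{F_i}$ is
normal and ${\mathcal E}_i$ is torsionfree, it follows that
${\mathcal T}_i=0$.

Thus $\cO(R_i)\otimes_k\cO_{X_{F_i}}\longrightarrow{\mathcal E}_i$ is a map of
trivial bundles on a projective variety, and it is given by a constant matrix.
This means that $Y_i=Z_i\times X_{F_i}$ with $Z_i$ of length $\ell_i$. Any
other such product contained in $Y$ has the same generic fiber over $X_{F_i}$,
by comparison of lengths. This gives the uniqueness.
\end{proof}

The next terms of $P_Y$ force the pieces $Y_i$ to meet. Let $\Gamma$ be a graph
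with vertex set $I$, and let $1\leq e\leq d-2$. Assume that
\begin{itemize}
\item for every edge $\epsilon=\{i,j\}$, the set $G_\epsilon=F_i\cap F_j$ has
$e$ elements and is contained in no third $F_l$, and
\item $|F_i\cap F_j|<e$ when $i\neq j$ are not adjacent.
\end{itemize}
Attach a positive integer $\mu_\epsilon$ to each edge.

\begin{lemma}\label{lem2}
Suppose that
$P_Y-\sum_i\ell_it^{F_i}+\sum_\epsilon\mu_\epsilon t^{G_\epsilon}$ has degree
less than $e$. Then for each edge $\epsilon=\{i,j\}$, the fiber product of
$Z_i$ and $Z_j$ over $X_{(F_i\cup F_j)^c}$ has length at least $\mu_\epsilon$.
\end{lemma}

\begin{proof}
For any $i\neq j$, let $Z_{ij}$ denote this fiber product. Then
$Y_i\cap Y_j=Z_{ij}\times X_{F_i\cap F_j}$. So the sheaf $\mathcal G$ in
\eqref{seq} has support of dimension at most $e$. For $\epsilon=\{i,j\}$, the
only pairwise intersection that can meet the generic fiber over
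$X_{G_\epsilon}$ is $Y_i\cap Y_j$. On that fiber, $\mathcal G$ is therefore
isomorphic to $\cO_{Y_i\cap Y_j}$. By $(*)$, the coefficient of
$t^{G_\epsilon}$ in $P_{\mathcal G}$ is the length of $Z_{ij}$.

The polynomial $P_{\mathcal K}=P_Y-\sum_i\ell_it^{F_i}+P_{\mathcal G}$ has
degree at most $e$, and its coefficient of $t^{G_\epsilon}$ is
${\rm length}(Z_{ij})-\mu_\epsilon$. This is nonnegative by $(*)$.
\end{proof}

\section{The Hilbert scheme attached to a complex}

Let $\Delta$ be a simplicial complex on the vertices $1,\ldots,r$, with
$r\geq1$. Take a set
$$
A\,=\,\{a_1,b_1,\ldots,a_r,b_r\}
$$
of $2r$ symbols. Let $\mathcal C$ be the family of subsets of $A$ consisting of
$\{a_1,\ldots,a_r\}$ and of the sets $\{b_j\mid j\in\tau\}$, where $\tau$ runs
over the nonempty subsets of $\{1,\ldots,r\}$ that are not faces of $\Delta$.
Put $J=\{0,1,\ldots,r\}\sqcup{\mathcal C}$, and define
$$
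S_0=A\, ,\qquad S_j=\{a_j,b_j\}\quad(1\leq j\leq r)\, ,\qquad
S_\alpha=\alpha\quad(\alpha\in{\mathcal C})\, .
$$
Note that
\begin{equation}\label{one}
|S_\alpha\cap S_j|\,\leq\,1\qquad\text{for }\alpha\in{\mathcal C},\
1\leq j\leq r\, .
\end{equation}

Let $I$ consist of three symbols $\alpha,\alpha',\alpha''$ for each
$\alpha\in J$. Set $\ell_0=r+1$, set $\ell_\alpha=2$ for
$\alpha\in J\setminus\{0\}$, and set $\ell_{\alpha'}=\ell_{\alpha''}=1$ for all
$\alpha\in J$. Let $\Gamma$ be the graph on $I$ with the edges
$$
\{\alpha,\alpha'\},\ \{\alpha,\alpha''\}\quad(\alpha\in J)\, ,\qquad
\{0,\alpha\}\quad(\alpha\in J\setminus\{0\})\, .
$$
For each of these edges put $\mu_\epsilon=\ell_\alpha$.

Let $e=2r+1$. Choose a set $G_\epsilon$ with $e$ elements for each edge, and a
set $D_i$ with at least two elements for each vertex, all disjoint from one
another and from $A$. Put $A(\alpha)=\emptyset$ and
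$A(\alpha')=A(\alpha'')=S_\alpha$, and define
$$
B(i)\,=\,D_i\cup\bigcup_{\epsilon\ni i}G_\epsilon\, ,\qquad
F_i\,=\,A(i)\cup B(i)\, .
$$
We adjust the sizes of the $D_i$ so that all the $F_i$ have the same size $d$.
Then $d\geq e+2$. We have $F_i\cap F_j=G_\epsilon$ for an edge
$\epsilon=\{i,j\}$, and $F_i\cap F_j\subset A$ for any other pair $i\neq j$. So
the assumptions of the previous section hold.

Let $N$ be any finite set containing all the $F_i$. Define
\begin{equation}\label{P}
P\,=\,\sum_{i\in I}\ell_i\,t^{F_i}-\sum_\epsilon\mu_\epsilon t^{G_\epsilon}
+\Big(t^A-\sum_{i\in I}\ell_i\,t^{A(i)}+\sum_\epsilon\mu_\epsilon\Big)\, ,
\end{equation}
and let $H=\Hilb^P(X_N)$. The expression in parentheses has degree less than
$e$. Hence Lemmas \ref{lem1} and \ref{lem2} apply to every $Y\in H$.

\begin{proposition}\label{prop2}
Let $Y\in H$ and $\alpha\in J$. Then $Z_\alpha$ is the product of a subscheme
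$W_\alpha\subset X_A$ with a reduced point. The coordinates indexed by
$A\setminus S_\alpha$ are constant on the scheme $W_\alpha$, and
$W_\alpha\subset W_0$.
\end{proposition}

\begin{proof}
The scheme $Z_{\alpha'}$ is a reduced point. By Lemma \ref{lem2}, one fiber of
$$
Z_\alpha\,\longrightarrow\,X_{(F_\alpha\cup F_{\alpha'})^c}
$$
has length at least $\ell_\alpha$, so it is all of $Z_\alpha$. The same holds
with $\alpha''$ in place of $\alpha'$. Since
$F_{\alpha'}\cap F_{\alpha''}=S_\alpha$, every coordinate indexed by
$F_\alpha^c\setminus S_\alpha$ is constant on $Z_\alpha$. This gives the first
two assertions.

For $\alpha\neq0$, the set $(F_0\cup F_\alpha)^c$ contains $A$. So $Z_0$ and
$Z_\alpha$ both embed in $X_{(F_0\cup F_\alpha)^c}$, and their fiber product is
the intersection of their images. By Lemma \ref{lem2}, it has length at least
$\ell_\alpha$. Hence $W_\alpha\subset W_0$.
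\end{proof}

A morphism from a scheme of length two to $\PP^1$ is either constant or a
closed immersion. For $1\leq j\leq r$, let $T_j(Y)\subset S_j$ be the set of
those $c$ for which the projection of $W_j$ to the factor $c$ is a closed
immersion. It is nonempty, because $W_j$ embeds in $X_{S_j}$.

\begin{lemma}\label{lem3}
For every $Y\in H$ and $\alpha\in{\mathcal C}$, there is a $j\in\{1,\ldots,r\}$
with $T_j(Y)\subset S_\alpha$.
\end{lemma}

\begin{proof}
Otherwise, choose $c_j\in T_j(Y)\setminus S_\alpha$ for every $j$. Let $f_j$ be
an affine coordinate on the factor $c_j$ that is regular on $W_0$. By
Proposition \ref{prop2}, the function $f_j$ is constant on $W_\alpha$, and on
$W_i$ for $i\in\{1,\ldots,r\}\setminus\{j\}$. It is not constant on $W_j$.
Hence $1,f_1,\ldots,f_r$ are linearly independent in $\cO(W_0)$. They form a
basis, since $W_0$ has length $r+1$. So every function on $W_0$ is constant on
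its closed subscheme $W_\alpha$, which has length two. This is a contradiction.
\end{proof}

We now determine the fixed locus. Take homogeneous coordinates $(x_c:y_c)$ on
the factors. Let $U={\mathbb G}_a^N$ act by
$(x_c:y_c)\longmapsto(x_c:y_c+u_cx_c)$. It has one fixed point on each $X_F$,
given by the equations $x_c=0$, and we denote this point by $o$. Identify the
tangent space of $X_A$ at $o$ with $k^A$. For a linear subspace $V\subset k^A$,
let $o_V$ be the subscheme of the first infinitesimal neighborhood of $o$ with
tangent space $V$. It has length $1+\dim V$, and it is preserved by $U$.

Let
$$
\Sigma\,\subset\,\prod_{\alpha\in J\setminus\{0\}}\PP(k^{S_\alpha})
$$
be the closed set of tuples of lines $v=(v_\alpha)$ such that
$v_\alpha\subset v_1\oplus\cdots\oplus v_r$ for all $\alpha\in{\mathcal C}$.
For $v\in\Sigma$, put $v_0=v_1\oplus\cdots\oplus v_r$, and define subschemes of
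$X_A$ by
$$
M_\alpha=o_{v_\alpha}\, ,\qquad
M_{\alpha'}=M_{\alpha''}=X_{S_\alpha}\times\{o\}\qquad(\alpha\in J)\, .
$$
Let $Y(v)\subset X_N$ be the schematic union of the subschemes
$M_i\times X_{B(i)}\times\{o\}$, $i\in I$.

\begin{proposition}\label{prop3}
The map $v\longmapsto Y(v)$ is a bijection from $\Sigma$ to $H^U$.
\end{proposition}

\begin{proof}
We first show that $P_{Y(v)}=P$. Take all the $t_c$ large. Write a section of
$\cO(t-1)$ as $\sum_mf_m\,m$, where $m$ runs over the monomials in $x_c,y_c$,
$c\in N\setminus A$, and $f_m$ is a section on $X_A$. Let $\sigma(m)$ be the
set of $c$ such that $x_c$ divides $m$. The section vanishes on $Y(v)$ if and
only if each $f_m$ vanishes on $M(\sigma(m))$, where
$$
M(\sigma)\,=\,\bigcup_{i\,:\ \sigma\subset B(i)}M_i\, .
$$
Counting the monomials with a given $\sigma(m)$, we get
\begin{equation}\label{sum}
P_{Y(v)}\,=\,\sum_{\sigma\subset N\setminus A}P_{M(\sigma)}
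\prod_{c\in\sigma}(t_c-1)\, .
\end{equation}

If $\sigma\neq\emptyset$, the set of $i$ with $\sigma\subset B(i)$ is empty, a
single vertex, or an edge. For an edge $\epsilon=\{i,j\}$, one of $M_i,M_j$ is
a subscheme of length $\mu_\epsilon$ of the other. As
$P_{M_i}=\ell_it^{A(i)}$, in all three cases
$$
P_{M(\sigma)}\,=\,\sum_{i\,:\ \sigma\subset B(i)}\ell_it^{A(i)}
-\sum_{\epsilon\,:\ \sigma\subset G_\epsilon}\mu_\epsilon\, .
$$
For $\sigma=\emptyset$ we have $M(\sigma)=M_{0'}=X_A$. In that case the left
side minus the right side is the expression in parentheses in \eqref{P}. Now
substitute in \eqref{sum}, and use the identity
$\sum_{\sigma\subset D}\prod_{c\in\sigma}(t_c-1)=t^D$. This gives $P_{Y(v)}=P$.

Clearly $Y(v)$ is fixed by $U$. By the uniqueness in Lemma \ref{lem1}, it has
$W_\alpha=o_{v_\alpha}$, so it determines $v$.

Conversely, take $Y\in H^U$. By the same uniqueness, every $Z_i$ is preserved
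by $U$, and hence is supported at $o$. Proposition \ref{prop2} shows that, for
$\alpha\neq0$, we have $W_\alpha=o_{v_\alpha}$ with $v_\alpha$ a line in
$k^{S_\alpha}$. The scheme $W_0$ contains $W_1,\ldots,W_r$, whose union is
$o_{v_1\oplus\cdots\oplus v_r}$. Both have length $r+1$, so they coincide. The
inclusions $W_\alpha\subset W_0$ now say that $v\in\Sigma$. Finally, $Y$
contains $\bigcup_iY_i=Y(v)$ and has the same Hilbert polynomial. Therefore
$Y=Y(v)$.
\end{proof}

We also need to know how these objects vary with $Y$. A proper morphism of
finite type $k$--schemes that is bijective on points is a universal
homeomorphism. It induces an equivalence on finite \'etale coverings
\cite[Expos\'e IX, Th\'eor\`eme 4.10]{sga1}, and for $k={\mathbb C}$ it is a
homeomorphism in the classical topology. Consider the closed subset
$$
H'\,=\,\{(Y,(Z_i))\mid Z_i\times X_{F_i}\subset Y\text{ for all }i\}
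\,\subset\,H\times\prod_i\Hilb^{\ell_i}(X_{F_i^c})\, .
$$
By Lemma \ref{lem1}, the projection $H'\longrightarrow H$ is such a morphism.
Hence $Z_i$ depends continuously on $Y$. In particular, the condition
$c\in T_j(Y)$ is Zariski open. Furthermore, $\Sigma$ and the inverse image of
$H^U$ in $H'$ map bijectively onto the same closed subset of
$\prod_i\Hilb^{\ell_i}(X_{F_i^c})$. So the bijection in Proposition \ref{prop3}
is a homeomorphism, and it identifies the coverings of $H^U$ with those of
$\Sigma$.

\section{Fundamental group of the Hilbert scheme}

We order tuples of sets by inclusion in each entry. Let $\cQ$ be the set of
tuples $(T_1,\ldots,T_r)$ of nonempty subsets $T_j\subset S_j$ such that every
$S_\alpha$, $\alpha\in{\mathcal C}$, contains some $T_j$. By Lemma \ref{lem3},
we have a map
\begin{equation}\label{rho}
H\,\longrightarrow\,\cQ\, ,\qquad Y\,\longmapsto\,(T_1(Y),\ldots,T_r(Y))\, .
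\end{equation}

Let $\cP$ be the set of tuples $T=(T_\alpha)_{\alpha\in J\setminus\{0\}}$ of
nonempty subsets $T_\alpha\subset S_\alpha$ with the following property: if
$\alpha\in{\mathcal C}$, $1\leq j\leq r$ and $c\in T_\alpha\cap S_j$, then
$T_j=\{c\}$. Both $\cP$ and $\cQ$ are stable under replacing the entries by
nonempty subsets. Forgetting the entries indexed by $\mathcal C$ gives a map
$\cP\longrightarrow\cQ$.

By \eqref{one}, for $\alpha\in{\mathcal C}$ the space
$(v_1\oplus\cdots\oplus v_r)\cap k^{S_\alpha}$ is spanned by those coordinate
axes of $k^{S_\alpha}$ that occur among $v_1,\ldots,v_r$. Therefore
$$
\Sigma\,=\,\bigcup_{T\in\cP}\Sigma_T\, ,\qquad
\Sigma_T\,=\,\prod_\alpha\PP(k^{T_\alpha})\, .
$$
Let $|\cP|$ be the polyhedron obtained by replacing each $\PP(k^{T_\alpha})$
here by the simplex with vertex set $T_\alpha$. Define $|\cQ|$ in the same way.

\begin{lemma}\label{lem4}
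The projection $|\cP|\longrightarrow|\cQ|$ is a homotopy equivalence, and
$|\cQ|$ is homeomorphic to $|\Delta|$.
\end{lemma}

\begin{proof}
The fiber over an interior point of the cell $(T_1,\ldots,T_r)$ is a product
of simplices, one for each $\alpha\in{\mathcal C}$. The vertex set of that
simplex is the union of the $T_j$ contained in $S_\alpha$, and it is nonempty.
So the projection is a surjection of compact polyhedra whose fibers are convex
polytopes. Such a map induces isomorphisms on all homotopy groups \cite{Sm},
and hence is a homotopy equivalence.

Let $s_j$ be the barycentric coordinate of $a_j$ on the simplex with vertex set
$S_j$. Then $|\cQ|$ is the set of $s\in[0,1]^r$ such that some $s_j$ equals
$1$, and every nonface of $\Delta$ contains an index $j$ with $s_j=0$. The
second condition says that $\{j\mid s_j>0\}$ is a face. This is the standard
cubical subdivision of $\Delta$, and $s\longmapsto s/\sum_js_j$ maps it
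homeomorphically to $|\Delta|$.
\end{proof}

Let $\mathcal R$ be $\cP$ or $\cQ$. A \emph{local system} $L$ on $\mathcal R$
consists of sets $L(T)$ and compatible bijections $L(T')\longrightarrow L(T)$
for $T\leq T'$. When we deal with finite \'etale coverings, the sets are
required to be finite.

Suppose that $\rho:M\longrightarrow{\mathcal R}$ is a map for which all the
sets $M[T]=\{x\mid\rho(x)\geq T\}$ are open. The intersection
$M[T]\cap M[T']$ is either empty or equal to $M[T\cup T']$, where the union is
taken in each entry. So a local system $L$ lets us glue the trivial coverings
$M[T]\times L(T)$ into a covering $M_L$ of $M$. This applies to the map
\eqref{rho}. It also applies to the maps from $\Sigma$ and $|\cP|$ to $\cP$,
and from $|\cQ|$ to $\cQ$, which record the nonzero coordinates.

\begin{lemma}\label{lem5}
The functor $L\longmapsto\Sigma_L$ is an equivalence from local systems on
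$\cP$ to coverings of $\Sigma$. Likewise, local systems on $\mathcal R$ are
equivalent to topological coverings of $|{\mathcal R}|$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a covering of $\Sigma$. Each $\Sigma_T$ is connected and
simply connected. So the sets $L(T)$ of sections of $\varphi$ over $\Sigma_T$
form a local system. An element of $L(T)$ extends uniquely over each
$\Sigma_{T'}$ with $T'\geq T$. Two such extensions agree on
$\Sigma_{T'}\cap\Sigma_{T''}=\Sigma_{T'\cap T''}$, because this is connected
and contains $\Sigma_T$.

These finitely many closed sets $\Sigma_{T'}$ cover $\Sigma[T]$. In the
topological case, the extensions therefore glue to a section over $\Sigma[T]$.
In the finite \'etale case, their images form a closed subset of
$\varphi^{-1}(\Sigma[T])$ that maps bijectively to $\Sigma[T]$. The finitely
many subsets so obtained partition $\varphi^{-1}(\Sigma[T])$, so they are also
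open, and they are again sections. In both cases $\varphi$ is identified with
$\Sigma_L$.

Conversely, for any local system $L$, the set of sections of $\Sigma_L$ over
$\Sigma_T$ is $L(T)$. Both constructions are functorial. The same argument
works for $|{\mathcal R}|$, with products of simplices in place of the
$\Sigma_T$.
\end{proof}

Write ${\rm Loc}$ and ${\rm Cov}$ for the categories of local systems and of
coverings. We have functors
\begin{equation}\label{fun}
{\rm Loc}(\cQ)\longrightarrow{\rm Cov}(H)\longrightarrow{\rm Cov}(H^U)
\,\simeq\,{\rm Cov}(\Sigma)\,\simeq\,{\rm Loc}(\cP)\, .
\end{equation}
The set $T_j(Y(v))$ indexes the nonzero coordinates of $v_j$. Hence the
composition in \eqref{fun} is the pullback along $\cP\longrightarrow\cQ$, which
is an equivalence by Lemmas \ref{lem4} and \ref{lem5}. In particular, the
second arrow is essentially surjective. It is fully faithful by Corollary
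\ref{cor1}. Therefore both arrows in \eqref{fun} are equivalences.

So the category of finite \'etale coverings of $H$ is equivalent to the
category of finite coverings of $|\Delta|$. These categories determine the
connected components and the profinite fundamental groups, and we have proved:

\begin{theorem}\label{thm1}
The connected components of $H$ correspond bijectively to those of $|\Delta|$.
The algebraic fundamental group of a component of $H$ is the profinite
completion of the fundamental group of the corresponding component of
$|\Delta|$.
\end{theorem}

\begin{remark}
Connectedness already fails for curves. The Hilbert scheme of curves in
$(\PP^1)^4$ of multidegree $(2,2,2,2)$ with $\chi(\cO)=-1$ has exactly three
connected components. By Proposition \ref{prop1}, it suffices to show that it
has exactly three points fixed by $U$.

A fixed curve $Y$ is supported on the four axes through $o$. Invariance under
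translation along the $i$-th axis shows that $Y$ contains the product $Y_i$ of
that axis with a length two scheme, given by a nonzero tangent vector
$(v_{ij})_{j\neq i}$. Let $Y_0$ be the union of the $Y_i$. In the affine chart
around $o$, the cokernel of $\cO_{Y_0}\longrightarrow\bigoplus_i\cO_{Y_i}$ is
graded. It has dimensions $3$, $4$, $\kappa$ in degrees $0$, $1$, $2$, and it
vanishes in higher degrees. Here $\kappa$ is the dimension of the space of
$\lambda\in k^4$ satisfying $\lambda_iv_{ij}+\lambda_jv_{ji}=0$ for all
$i\neq j$. So $-1=\chi(\cO_Y)\geq\chi(\cO_{Y_0})=1-\kappa$, that is,
$\kappa\geq2$.

Take a solution with some $\lambda_i\neq0$, and take $j$ with $v_{ij}\neq0$.
Then $v_{ji}\neq0$. There is a nonzero solution vanishing at $i$, and it also
vanishes at $j$. This forces the vectors attached to the other two indices $p$
and $q$ to point along the $q$-th and the $p$-th axis respectively. A nonzero
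solution vanishing at $p$ gives the same conclusion for $i$ and $j$. For such
vectors $\kappa=2$, and so $Y=Y_0$. Thus the fixed points correspond to the
three ways of dividing the four factors into two pairs.
\end{remark}

\section{The topological fundamental group}

Now let $k={\mathbb C}$. We will lift the map \eqref{rho} to a continuous map
into the polyhedron $|\cQ|$.

Let $\delta$ be the chordal distance on $\PP^1$. For two distinct points
$(p,q)$ and $(p',q')$ of $\PP^1\times\PP^1$, put
$$
s\,=\,\frac{\delta(p,p')}{\delta(p,p')+\delta(q,q')}\,\in\,[0,1]\, .
$$
The two distances are the Hermitian norms of two sections of line bundles on
$(\PP^1\times\PP^1)^2$, and these sections generate the ideal of the diagonal.
On the blow-up of the diagonal, they have no common zero once they are divided
by an equation of the exceptional divisor. So $s$ extends continuously to the
blow-up. It is symmetric in the two points, and hence descends to a continuous
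function on $\Hilb^2(\PP^1\times\PP^1)$.

This function is $0$ exactly on the subschemes whose first projection is
constant, and it is $1$ exactly on those whose second projection is constant.
Its value on the tangent vector $(\xi,\eta)$ at $o$ is $|\xi|/(|\xi|+|\eta|)$.

For $Y\in H$, let $s_j(Y)$ be the value of $s$ on the image of $W_j$ in
$X_{S_j}$, with $a_j$ as the first factor. By Lemma \ref{lem3}, we get a
continuous map
$$
h\,=\,(s_1,\ldots,s_r)\,:\,H\,\longrightarrow\,|\cQ|\,\cong\,|\Delta|\, .
$$

\begin{theorem}\label{thm2}
The map $h$ has a right homotopy inverse. It is bijective on connected
components, and it induces an isomorphism of topological fundamental groups at
every base point.
\end{theorem}

\begin{proof}
Regard $|\cP|$ as the set of points of $\Sigma$ with nonnegative real
homogeneous coordinates. The composition
$$
|\cP|\,\hookrightarrow\,\Sigma\,\cong\,H^U\,\hookrightarrow\,H
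\,\stackrel{h}{\longrightarrow}\,|\cQ|
$$
is the projection, which is a homotopy equivalence by Lemma \ref{lem4}. This
gives the right homotopy inverse.

By Lemma \ref{lem5}, the first inclusion is bijective on $\pi_0$ and on
fundamental groups. Apply Proposition \ref{prop1} to the universal coverings of
the components of $H$. It shows that the second inclusion is bijective on
$\pi_0$ and surjective on fundamental groups. Since the composition is
bijective on both, so is $h$.
\end{proof}

\section{Complete flags}

Identify $N$ with $\{1,\ldots,m\}$, and take $n\geq2m$. Let $X$ be the variety
of complete flags $V_\bullet$ in $k^n$. Let $\pi:X\longrightarrow X'$ be the
map that forgets $V_1,V_3,\ldots,V_{2m-1}$. It is the fiber product of the $m$
projective line bundles $\PP(V_{2c}/V_{2c-2})$. The group ${\rm Pic}(X)$ is the
direct sum of ${\rm Pic}(X')$ and the free abelian group on the relative
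hyperplane bundles $L_c$. Let $H_X$ be the Hilbert scheme of those $Y\subset X$
for which
$$
\chi\Big(Y,\ \pi^*L\otimes\bigotimes_cL_c^{\,t_c-1}\Big)\,=\,P(t)
\qquad\text{for all }L\in{\rm Pic}(X')\text{ and all }t\, ,
$$
where $P$ is the polynomial \eqref{P}.

\begin{theorem}\label{thm3}
The conclusions of Theorems \ref{thm1} and \ref{thm2} hold for $H_X$.
\end{theorem}

\begin{proof}
Take $Y\in H_X$. For suitable large $t$, the sheaf
$\cO_Y\otimes\bigotimes_cL_c^{\,t_c-1}$ has no higher direct images under
$\pi$, and its direct image has support $\pi(Y)$. This direct image has a
constant Hilbert polynomial. So the schematic image $R$ of $Y$ in $X'$ is
finite. Trivialize the projective line bundles over $R$, and embed $R$ in some
$X_{N'}$. Then
$$
Y\,\subset\,X_N\times R\,\subset\,X_{N\sqcup N'}
$$
has Hilbert polynomial $P$. The index set in \eqref{P} was allowed to be any
set containing the $F_i$. Therefore Lemma \ref{lem1}, Proposition \ref{prop2}
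and Lemma \ref{lem3} apply to $Y$.

Let $X^{(i)}$ be the flag variety obtained from $X$ by forgetting $V_{2c-1}$
for $c\in F_i$. We conclude that there is a unique subscheme
$Z_i\subset X^{(i)}$ of length $\ell_i$ whose inverse image is contained in
$Y$, and that $Z_i$ is contained in a reduced fiber of
$X^{(i)}\longrightarrow X'$. The argument after Proposition \ref{prop3}, with
$X^{(i)}$ in place of $X_{F_i^c}$, shows that $Z_i$ depends continuously on
$Y$. The sets $T_j(Y)$ do not depend on the trivializations, so the map
\eqref{rho} is defined on $H_X$, and the condition $c\in T_j(Y)$ is open. For
$k={\mathbb C}$, the standard Hermitian form on ${\mathbb C}^n$ gives
continuously varying chordal distances on the fibers of the projective line
bundles. So the continuous map $h$ is defined on $H_X$ as well.

Let $U_X$ be the group of unipotent upper triangular matrices. It has a unique
fixed point on $X'$ and on each $X^{(i)}$. Identify the fiber of $\pi$ over the
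fixed point with $X_N$. Then $U_X$ acts on this fiber through its quotient $U$.
So every $Y(v)\subset X_N$ is a fixed point of $H_X$. Conversely, if $Y\in H_X$
is fixed, then every $Z_i$ is supported at the fixed point and is contained in
the fiber $X_{F_i^c}$ through it. The last paragraph of the proof of
Proposition \ref{prop3} then gives $Y=Y(v)$ for some $v\in\Sigma$.

Thus the fixed locus of $U_X$ is again identified with $\Sigma$, and the map
\eqref{rho} and the map $h$ have the same restrictions to it as before. These
facts and Proposition \ref{prop1} are all that the proofs of Theorems
\ref{thm1} and \ref{thm2} use about $H$.
\end{proof}

\begin{thebibliography}{SGA1}

\bibitem[Br]{Br} M. Brion, Multiplicity-free subvarieties of flag varieties,
in: \textit{Commutative algebra (Grenoble/Lyon, 2001)}, Contemp. Math. 331,
Amer. Math. Soc., 2003, 13--23.

\bibitem[CaS]{CaS} J. B. Carrell and A. J. Sommese, A generalization of a
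theorem of Horrocks, in: \textit{Group actions and vector fields}, Lecture
Notes in Math. 956, Springer, 1982, 23--28.

\bibitem[CS]{CS} D. Cartwright and B. Sturmfels, The Hilbert scheme of the
diagonal in a product of projective spaces, \textit{Int. Math. Res. Not.}
(2010), 1741--1771.

\bibitem[HS]{HS} M. Haiman and B. Sturmfels, Multigraded Hilbert schemes,
\textit{J. Algebraic Geom.} \textbf{13} (2004), 725--769.

\bibitem[Ha]{Ha} R. Hartshorne, Connectedness of the Hilbert scheme,
\textit{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{29} (1966), 5--48.

\bibitem[Ho]{Ho} G. Horrocks, Fixed point schemes of additive group actions,
\textit{Topology} \textbf{8} (1969), 233--242.

\bibitem[Je]{Je} J. Jelisiejew, Pathologies on the Hilbert scheme of points,
\textit{Invent. Math.} \textbf{220} (2020), 581--610.

\bibitem[KP]{KP} B. Kim and R. Pandharipande, The connectedness of the moduli
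space of maps to homogeneous spaces, in: \textit{Symplectic geometry and mirror
symmetry (Seoul, 2000)}, World Scientific, 2001, 187--201.

\bibitem[Sa]{Sa} F. Santos, Non-connected toric Hilbert schemes,
\textit{Math. Ann.} \textbf{332} (2005), 645--665.

\bibitem[Se]{Se} S.-H. Seong, The Hilbert scheme of the Grassmannian is not
connected, \textit{Comm. Algebra} \textbf{48} (2020).

\bibitem[SGA1]{sga1} A. Grothendieck, \textit{Rev\^etements \'etales et groupe
fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Sm]{Sm} S. Smale, A Vietoris mapping theorem for homotopy,
\textit{Proc. Amer. Math. Soc.} \textbf{8} (1957), 604--610.

\bibitem[Va]{Va} R. Vakil, Murphy's law in algebraic geometry: badly-behaved
deformation spaces, \textit{Invent. Math.} \textbf{164} (2006), 569--590.

\end{thebibliography}

\end{document}
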